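# Nagata compactification for algebraic stacks with finite diagonal

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every separated algebraic stack of finite type with finite stabilizers is an open substack of a proper algebraic stack with finite stabilizers. The base may be any quasi-compact and quasi-separated scheme, algebraic space, or stack with quasi-finite diagonal. There is no hypothesis on the characteristic, the stabilizers may be wild or non-reduced, and the stack need not be a global quotient. As a consequence, Temkin's decomposition theorem extends to stacks.

## 1. Introduction

### Previous results

Nagata proved that a separated morphism of finite type between noetherian schemes is an open immersion followed by a proper morphism [N]. The theorem holds for quasi-compact and quasi-separated (qcqs) schemes [C]. Temkin [T] reproved it with relative Riemann–Zariski spaces, in the form of a decomposition theorem: a morphism of qcqs schemes is separated if and only if it is an affine morphism followed by a proper one. He suggested that his method might apply to algebraic spaces and perhaps to certain stacks.

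The case of algebraic spaces is due to Conrad, Lieblich and Olsson [CLO], extending work of Raoult; see also [TT]. For stacks, the best previous results known to me are the following.

* Kresch [Kr] compactifies separated Deligne–Mumford quotient stacks with quasi-projective coarse space in characteristic zero.
* Rydh [R1, Theorem F], in an unpublished manuscript, constructs tame Deligne–Mumford compactifications of separated, finite type, strictly tame morphisms of Deligne–Mumford stacks. This settles characteristic zero.

Neither result covers wild Deligne–Mumford stacks or stacks with non-reduced stabilizers.

### New results

**Theorem A.** *Let $S$ be a qcqs algebraic stack with quasi-finite diagonal, and let $f:X\to S$ be a morphism of finite type with finite diagonal. Then $f$ factors as an open immersion $X\to\overline X$ followed by a proper morphism $\overline X\to S$ with finite diagonal.*

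A separated morphism with affine relative stabilizers has finite diagonal. So the theorem covers all such morphisms of finite type, and in particular all separated Deligne–Mumford stacks of finite type over a field or over $\mathbb Z$. Without a hypothesis on stabilizers, compactifications need not exist (Example 7.1).

**Corollary B.** *Let $X$ and $S$ be quasi-compact algebraic stacks with quasi-finite and separated diagonals. A morphism $X\to S$ is separated if and only if it is an affine morphism followed by a proper morphism with finite diagonal.*

**Corollary C.** *Let $X=[P/\mathrm{GL}_n]$ be separated and of finite type over a field, where $P$ is an algebraic space. Then $X$ is open in a proper stack $[\overline P/\mathrm{GL}_n]$, where $\overline P$ is an algebraic space.*

In characteristic zero, a finite diagonal is unramified, so we obtain a new proof of Rydh's theorem in that case. In positive characteristic, our compactification of a Deligne–Mumford stack may have non-reduced stabilizers on the boundary. We do not decide whether it can always be chosen Deligne–Mumford.

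### The method

Local compactifications have to be modified before they can be glued. One therefore needs a cofinal class of stacky modifications that extend from open substacks. In the tame case, root stacks and blow-ups provide such a class.

We encode stack structure by a faithful vector bundle instead. Vector bundles always extend after a modification, and we let the extension determine the boundary stabilizers. For instance, in characteristic $p$ the unipotent matrix with upper entry $t$ generates $\mathbb Z/p\subset \mathrm{GL}_2(k((t)))$. Its closure over $k[[t]]$ is a finite group scheme with special fibre $\alpha_p$. Allowing such degenerations gives the key result, Theorem 4.5.

Section 5 derives a cofinal extendable class from this. Section 6 glues by the back-and-forth argument of [T, Theorem 3.5.1], which comes from Raynaud's theory of formal models. The use of étale neighbourhoods and Weil restrictions follows the dévissage of [RG, I, §5.7] and [R2].

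## 2. Conventions and tools

In Sections 2–6, a **stack** is an algebraic stack of finite type over $\mathbb Z$ with finite diagonal, and a **space** is a stack that is an algebraic space. We write "algebraic stack" when these conditions are not imposed.

Stacks are closed under fibre products, and every morphism of stacks has finite diagonal. Hence graphs and sections of morphisms of stacks are finite. Subscripts denote base change.

Let $M\subset B$ be open and let $Y$ be a stack over $B$. An **$M$-modification** of $Y$ is a proper morphism of stacks $Y'\to Y$ that is an isomorphism over $Y_M$. It need not be representable. We identify $Y'_M$ with $Y_M$.

A **compactification** of $X\to Y$ is a factorization into a schematically dense open immersion $X\to\overline X$ and a proper morphism $\overline X\to Y$ with finite diagonal. Density can always be arranged by taking the schematic closure, and we do so without comment. It has a consequence that we use constantly:

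$$\text{if } U\subset Y \text{ is open and } X_U\to U \text{ is proper, then } \overline X_U=X_U. \tag{$*$}$$

Indeed, $X_U$ is open, closed and dense in $\overline X_U$.

An **étale neighbourhood** of a closed subset $C\subset B$ is an étale morphism $W\to B$ that is an isomorphism over $C_{\rm red}$. It is also an étale neighbourhood of every closed subset of $C$. If $B$ is a space, we require $W$ to be a space.

We use the following known results.

**(F1) Coarse spaces** [KM], [R3]. A stack $X$ has a coarse space $X\to X_{\rm cs}$. This is a proper quasi-finite homeomorphism onto a space. It is initial among maps to algebraic spaces and commutes with flat base change.

**(F2) Nagata's theorem for spaces** [CLO, Theorem 1.2.1]. Every morphism of spaces has a compactification by a space.

**(F3) Flattening** [RG, I, 5.7.9–5.7.10]. Let $H\to B$ be a morphism of spaces that is flat (respectively quasi-finite) over an open $M\subset B$. There is a blow-up $B'\to B$, with centre disjoint from $M$, such that the strict transform of $H$ is flat (respectively quasi-finite) over $B'$.

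**(F4) Extension** [LMB, 15.4, 15.5, 16.5]. On a noetherian algebraic stack $Y$, every quasi-coherent sheaf is the filtered union of its coherent subsheaves. Coherent sheaves on an open $U\subset Y$ extend to $Y$. A finite morphism $Z\to U$ extends to a finite morphism $\overline Z\to Y$ in which $Z$ is schematically dense.

These extensions can be made equivariant for a finite group acting over $Y$. One replaces the extension, viewed inside the direct image from $U$, by the subsheaf or subalgebra generated by its translates.

**(F5) Chevalley's theorem** [Kn, III.4.1]. A separated noetherian algebraic space that admits a finite surjection from an affine scheme is affine.

**(F6) Gluing** [R2, Theorems A–C and §3]. Let $Y$ be an algebraic stack, $V\subset Y$ an open substack, and $W\to Y$ an étale neighbourhood of $Y\setminus V$. Algebraic stacks over $V$ and over $W$, together with an isomorphism over $V\times_YW$, glue uniquely to an algebraic stack over $Y$. Morphisms glue in the same way. Since $V\sqcup W\to Y$ is an étale cover, properness and finiteness of the diagonal can be checked on the two pieces.

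A **chart** at a point $\eta$ of a space $B$ is an étale morphism of spaces $W\to B$, with $W$ a scheme, together with a point $w$ over $\eta$ having the same residue field. The limit of the charts is the henselization $B^h$ at $\eta$.

**Lemma 2.1.** *Let $B$ be a space and $\eta\in B$.*

*(a) Suppose that $V\subset B$ is open and $\eta$ is a generic point of $B\setminus V$. Any chart at $\eta$ can be shrunk around $w$ to an étale neighbourhood $W\to V^+$ of $C=V^+\setminus V$, where $V^+\supset V$ is open in $B$ and $C$ is irreducible with generic point $\eta$.*

*(b) If $T$ is a stack that is proper and quasi-finite over $B$, then for some chart $W$ at $\eta$ the stack $T_W$ has a finite flat cover by a scheme.*

*Proof.* (a) Put $D=(B\setminus V)_{\rm red}$. The map $W_D\to D$ induces an isomorphism from an open neighbourhood $C'$ of $w$ onto an irreducible open neighbourhood $C$ of $\eta$. Remove $W_D\setminus C'$ from $W$, and put $V^+=V\cup C$.

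(b) By [R2, Theorem 7.1] there is a quasi-finite flat surjection $H\to T$ with $H$ an affine scheme. Write $H_{B^h}=Z\sqcup H'$, where $Z$ is finite over $B^h$ and $H'$ has empty closed fibre. Then $Z\to T_{B^h}$ is finite and flat. Its image is open and contains the closed fibre, so it is surjective by properness. This cover descends to a chart. ∎

## 3. Representable modifications

**Lemma 3.1.** *A morphism of stacks $f:X\to Y$ factors as $X\to U\to Y'\to Y$, where $X\to U$ is proper and quasi-finite, $U\to Y'$ is an affine open immersion, and $Y'\to Y$ is proper and representable. If $f$ is representable, it has a representable compactification.*

*Proof.* Put $M=X_{\rm cs}$ and choose a compactification $M\subset B$ over $Y_{\rm cs}$. After blowing up $B\setminus M$, the map $M\to B$ is affine. Take $Y'=Y\times_{Y_{\rm cs}}B$ and $U=Y'_M$. The map $X\to U$ is a graph followed by a base change of $X\to M$, so it is proper and quasi-finite. If $f$ is representable, then $X\to U$ is finite, and it extends over $Y'$ by (F4). ∎

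The next lemma is close to a step in the Stacks Project's proof of (F2).

**Lemma 3.2.** *Let $M$ be open in a space $B$, and let $W\to M$ be an étale neighbourhood of a closed subset $C\subset M$. After replacing $B$ by a representable $M$-modification, there is an étale neighbourhood $\widetilde W\to B$ of the closure $\overline C$ with $\widetilde W_M=W$.*

*Proof.* Give closed subsets their reduced structure. Choose a compactification $\overline W$ of $W\to B$. The subset $W_C\cong C$ is proper over $M$, hence closed in $\overline W_M$. It is disjoint from the closed subset $D=\overline W_M\setminus W$.

Blow up the scheme-theoretic intersection of their closures in $\overline W$. This changes nothing over $M$ and makes the closures disjoint. Then $H=\overline W\setminus\overline D$ satisfies $H_M=W$, and the closure of $W_C$ in $H$ is proper over $B$.

Both properties are preserved when we blow up $B$ outside $M$ and take the strict transform of $H$. By (F3) we may therefore assume that $H\to B$ is flat.

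The morphism $H_{\overline C}\to\overline C$ is flat and separated, and is an isomorphism over the schematically dense open $C$. Its diagonal is a closed immersion that, by flatness, is an isomorphism over a schematically dense open. So the diagonal is an isomorphism. Thus $H_{\overline C}\to\overline C$ is a flat monomorphism of finite type, hence an open immersion. It is surjective because the closure of $W_C$ is proper over $B$.

It follows that $H\to B$ is étale along $H_{\overline C}\cong\overline C$. Let $\widetilde W$ be its étale locus. ∎

**Proposition 3.3.** *Let $E\to B$ be an étale morphism of spaces, $M\subset B$ an open subspace, and $Y$ a stack over $B$. For every representable $M$-modification $X\to Y_E$ there is a representable $M$-modification $Y'\to Y$ such that $Y'_E\to Y_E$ factors through $X$.*

*Proof.* A *stage* consists of

* an open $V\subset B$ containing $M$;
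* a representable $M$-modification $Y'\to Y$;
* a finite morphism $X'\to X\times_YY'$ such that $X'\to Y'_E$ is a $V$-modification.

The triple $(M,Y,X)$ is a stage, and a stage with $V=B$ proves the proposition. As $B$ is noetherian, it suffices to enlarge $V$ when $V\ne B$.

*Step 1.* Let $\eta$ be a generic point of $B\setminus V$. Over the henselization, and hence over some chart $(W,w)$, we have $E_W=F\sqcup F'$, where $F\to W$ is finite étale and $F'$ has no point over $w$.

Shrink $W$ as in Lemma 2.1(a), obtaining $V^+$ and $C$. The image of $F'$ is open and misses $w$, so it misses $W_C$. Therefore $F\to E_{V^+}$ is an étale neighbourhood of $E_C$.

*Step 2.* Let $R\to Y'_W$ be the Weil restriction of $X'_F=X'\times_EF\to Y'_F$ along $Y'_F\to Y'_W$. Thus a lift of $T\to Y'_W$ to $R$ is a lift of $T\times_WF\to Y'_F$ to $X'_F$.

Étale locally on $W$ the cover $F$ splits. There $R$ is the fibre product over $Y'_W$ of the restrictions of $X'_F$ to the sheets. Hence $R$ is a stack and $R\to Y'_W$ is a $V$-modification. There is a tautological morphism $R_F\to X'_F$ over $Y'_F$.

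Glue $R$ to $Y'_V$ by (F6). This gives a $V$-modification $R^+\to Y'_{V^+}$.

*Step 3.* The morphism $R^+\to Y'$ is representable, because $X'\to Y'_E$ is. By Lemma 3.1 it has a representable compactification $Y''\to Y'$. By $(*)$ we have $Y''_{V^+}=R^+$, so $Y''\to Y'$ is a $V$-modification.

*Step 4.* Put $Q=X'\times_{Y'}Y''$. The morphism $Q\to Y''_E$ is an isomorphism over $E_V$, and has the tautological section over $F$. These two sections agree on the overlap, since the morphism is an isomorphism there. By (F6) they glue to a section over $E_{V^+}$.

This section is a finite morphism to $Q_{V^+}$. Extend it by (F4) to a finite morphism $X''\to Q$. Then $(V^+,Y'',X'')$ is a stage. ∎

Representability was used only in Step 3. We will reuse the other steps in Proposition 5.4.

## 4. Linear morphisms

A **norm cover** of an algebraic stack $X$ is a finite surjective morphism $q:Z\to X$, with an action of a finite group $\Gamma$ on the $\mathcal O_X$-algebra $q_*\mathcal O_Z$, satisfying the following condition. For every morphism $\operatorname{Spec}A\to X$, with $Z_A=\operatorname{Spec}D$, and every $d\in D$, the element
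$$N(d)=\prod_{\gamma\in\Gamma}\gamma(d)$$
lies in the image of $A$.

Norm covers need not be flat. They are stable under arbitrary base change.

Suppose that $\operatorname{Spec}A\to X$ is a smooth atlas and that $d_1,\dots,d_r$ generate the $A$-module $D$. Then the condition is equivalent to
$$\text{all coefficients of } N\Big(\sum_i t_id_i\Big)\in D[t_1,\dots,t_r] \text{ lie in the image of } A. \tag{$**$}$$
Necessity follows by using the algebra $A[t_1,\dots,t_r]$. Conversely, $(**)$ gives the condition for all $A$-algebras by specializing the $t_i$. This suffices, because membership in the image can be tested after a faithfully flat extension.

**Lemma 4.1.** *Suppose that a stack $X$ has a finite flat cover by a scheme. Then it has a norm cover by a scheme, and a vector bundle of constant rank whose frame bundle is an algebraic space.*

*Proof.* Let $H=\operatorname{Spec}_X\mathcal H$ be the cover. Taking disjoint copies over the connected components of $X$, we may assume that it has constant degree $m$.

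The stabilizer of a geometric point $x$ acts freely on the nonempty scheme $H_x$. It therefore acts faithfully on the fibre of $\mathcal H$ at $x$. So the frame bundle of $\mathcal H$ has trivial stabilizers and is an algebraic space, as in [EHKV].

Put $\mathcal T=(\mathcal H^{\otimes m})^{S_m}$. By $(**)$, the morphism $\operatorname{Spec}\mathcal H^{\otimes m}\to\operatorname{Spec}\mathcal T$ is a norm cover with group $S_m$. The operator $\sum_\sigma\operatorname{sgn}(\sigma)\sigma$ on $\mathcal H^{\otimes m}$ is $\mathcal T$-linear, and its image is a line bundle isomorphic to $\det\mathcal H$. The action of $\mathcal T$ on this line bundle gives an algebra map $\mathcal T\to\mathcal O_X$.

Pull back the norm cover along the resulting section $X\to\operatorname{Spec}\mathcal T$. The pullback is closed in $H\times_X\dots\times_XH$, so it is a scheme. ∎

The map $\mathcal T\to\mathcal O_X$ is the Grothendieck–Deligne norm. Compare the $S_m$-closure of [BS].

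The next lemma extends the base of a norm cover, given an extension of its total space. Its proof is a variant of the Artin–Tate argument.

**Lemma 4.2.** *Let $U\to T$ be an affine open immersion of noetherian algebraic stacks. Let $X\to U$ be affine of finite type, and let $Z\to X$ be a norm cover with group $\Gamma$. Let $\overline Z\to T$ be affine of finite type, with a $\Gamma$-action over $T$. Assume that $\overline Z_U=Z$ equivariantly and that $Z$ is schematically dense in $\overline Z$.*

*Then there is an affine morphism of finite type $\overline X\to T$ with $\overline X_U=X$, such that $Z\to X$ extends to a norm cover $\overline Z\to\overline X$ over $T$.*

*Proof.* The algebraic stacks $X$, $Z$ and $\overline Z$ are affine over $T$. Let $\mathcal A$, $\mathcal D$ and $\mathcal D^+$ be the corresponding $\mathcal O_T$-algebras. We have a map $\phi:\mathcal A\to\mathcal D$ and a $\Gamma$-stable inclusion $\mathcal D^+\subset\mathcal D$. Put
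$$\mathcal A^+=\phi^{-1}(\mathcal D^+).$$
This is a quasi-coherent algebra that agrees with $\mathcal A$ on $U$. By (F4) it is the filtered union of its subalgebras $\mathcal A_\lambda$ of finite type.

Fix a smooth affine atlas of $T$, and use roman letters for sections over it. For $d\in D^+$, the polynomial $N(t-d)$ is monic and has $d$ as a root. Its coefficients lie in
$$\phi(A)\cap D^+=\phi(A^+).$$
So $D^+$ is integral over $A^+$. Since $D^+$ is of finite type over the atlas, it is finite over some $A_{\lambda_0}$.

Choose module generators $d_1,\dots,d_r$ of $D^+$ over $A_{\lambda_0}$. The finitely many coefficients of $N(\sum t_id_i)$ also lie in $\phi(A)\cap D^+$. Choose $\lambda\ge\lambda_0$ such that they lie in $\phi(A_\lambda)$ and such that $\mathcal A_\lambda|_U=\mathcal A|_U$.

Put $\overline X=\operatorname{Spec}_T\mathcal A_\lambda$. The morphism $\overline Z\to\overline X$ is finite and satisfies $(**)$. Since $Z\to X$ is surjective, $\ker\phi$ consists of nilpotent elements. Hence $\overline Z\to\overline X$ is surjective too. ∎

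**Lemma 4.3.** *Let $U$ be open in a stack $Y$. A vector bundle of constant rank on $U$ and a norm cover of $U$ both extend to some representable $U$-modification of $Y$.*

*Proof.* Let $n$ be the rank. Extend the bundle to a coherent sheaf, and replace $Y$ by the Grassmannian of its rank $n$ locally free quotients. This is a representable $U$-modification, and the universal quotient extends the bundle. Blow up $Y\setminus U$ to make $U\to Y$ affine.

By (F4), extend the cover to a finite equivariant $\overline Z\to Y$. Apply Lemma 4.2 with $T=Y$ and $X=U$. The resulting morphism $\overline X\to Y$ is affine and of finite type. It is universally closed because $\overline Z$ surjects onto $\overline X$. So it is a finite $U$-modification, and it carries both extensions. ∎

**Definition 4.4.** A morphism of stacks $X\to Y$ is **linear** if there are a vector bundle $\mathcal E$ of constant rank on $X$ and a norm cover $Z\to X$ such that $Z$ and the frame bundle $\operatorname{Fr}(\mathcal E)$ are both representable over $Y$.

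Representable morphisms are linear. By Lemma 4.1, so is every morphism whose source has a finite flat cover by a scheme. The following two properties are immediate, the first by pulling back $\mathcal E$ and $Z$.

* **(P1)** If $X\to Y$ is linear, $Y'\to Y$ is any morphism of stacks, and $X'\to X\times_YY'$ is representable, then $X'\to Y'$ is linear.
* **(P2)** If $Y\to Y_0$ is representable, then $X\to Y$ is linear if and only if $X\to Y_0$ is.

**Theorem 4.5.** *Every linear morphism $X\to Y$ has a compactification $\overline X\to Y$ that is linear.*

*Proof.* Let $\mathcal E$, $Z$ and $\Gamma$ be the given data, and let $n$ be the rank of $\mathcal E$. By (P2) we may replace $Y$ by any stack, proper and representable over $Y$, through which $X$ factors. By Lemma 3.1 we may thus assume that $X$ is proper and quasi-finite over an open $U\subset Y$, with $U\to Y$ affine. Then $Z\to U$ is proper, quasi-finite and representable, hence finite.

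*Step 1: extend the cover and the bundle on it.* By (F4), choose a finite $\Gamma$-equivariant extension $Z_0\to Y$ of $Z\to U$, and an equivariant coherent sheaf $\mathcal F$ on $Z_0$ extending $\mathcal E_Z$.

Let $G\to Z_0$ be the Grassmannian of rank $n$ locally free quotients of $\mathcal F$. It is proper and representable over $Y$, and $G_U=Z$. The group $\Gamma$ acts on $G$ over $Y$, and the universal quotient is an equivariant extension of $\mathcal E_Z$.

The morphism $G_{\rm cs}\to Y_{\rm cs}$ is quasi-finite over $U_{\rm cs}$. By (F3) there is a blow-up $B'\to Y_{\rm cs}$, centred outside $U_{\rm cs}$, over which its strict transform is quasi-finite. Put $Y'=Y\times_{Y_{\rm cs}}B'$, and let $\overline Z$ be the schematic closure of $Z$ in $G\times_YY'$.

The stack $\overline Z$ maps quasi-finitely to that strict transform. It is therefore quasi-finite over $B'$, and so over $Y'$. It is also proper and representable over $Y'$, hence finite over $Y'$.

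Replace $Y$ by $Y'$. The map $U\to Y$ remains affine. We now have a finite equivariant extension $\overline Z\to Y$ in which $Z$ is schematically dense, and an equivariant vector bundle $\Lambda$ on $\overline Z$ extending $\mathcal E_Z$.

*Step 2: construct $\overline X$.* Put $T=Y\times B\mathrm{GL}_n$. The bundles $\mathcal E$ and $\Lambda$ define morphisms $X\to T_U$ and $\overline Z\to T$. Their base changes along the smooth cover $Y\to T$ are
$$\operatorname{Fr}(\mathcal E)\to U\qquad\text{and}\qquad \operatorname{Fr}(\Lambda)\to Y.$$

The second morphism is affine, because $\overline Z\to Y$ is finite. The first is representable and separated, and its source has the finite cover $\operatorname{Fr}(\mathcal E_Z)$, which is affine over $U$. So the first is affine by (F5).

The actions of $\Gamma$ and $\mathrm{GL}_n$ on $\operatorname{Fr}(\Lambda)$ commute. Thus $\Gamma$ acts on $\overline Z$ over $T$, extending its action on $Z$. Lemma 4.2 now gives an affine morphism of finite type $\overline X\to T$ with $\overline X_U=X$, and a norm cover $\overline Z\to\overline X$.

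*Step 3: properness.* The morphism $\overline X\to Y$ is of finite type and has affine diagonal $\Delta$, since this holds for $T\to Y$. The composite of the surjection $\overline Z\to\overline X$ with $\Delta$ is
$$\overline Z\longrightarrow\overline Z\times_Y\overline Z\longrightarrow\overline X\times_Y\overline X,$$
which is finite. Hence $\Delta$ is universally closed. Being affine and of finite type, it is finite.

Likewise $\overline X\to Y$ is universally closed, because $\overline Z\to Y$ is finite. So $\overline X\to Y$ is proper with finite diagonal. The affine morphism $\overline X\to T$ and the cover $\overline Z$ show that it is linear. ∎

## 5. Elementary morphisms and a Chow lemma

**Definition 5.1.** A morphism of stacks $X\to Y$ is **elementary** if there are a morphism $X\to M$ to a space, a closed subset $C\subset M$, and an étale neighbourhood $W\to M$ of $C$, such that $X_{M\setminus C}\to Y$ is representable and $X_W\to Y$ is linear.

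By pulling back $C$ and $W$, one may always take $M=X_{\rm cs}$. Linear morphisms are elementary, and (P1) and (P2) hold for elementary morphisms.

**Proposition 5.2.** *Every elementary morphism $X\to Y$ has an elementary compactification.*

*Proof.* Take $M=X_{\rm cs}$, and $C$ and $W$ as in the definition. By (F2) and Lemma 3.2, the space $M$ is open in a space $B$, proper over $Y_{\rm cs}$, for which there is an étale neighbourhood $\widetilde W\to B$ of $\overline C$ with $\widetilde W_M=W$. Put
$$V=B\setminus\overline C,\qquad E=V\times_B\widetilde W.$$
By (P2) we may replace $Y$ by $Y\times_{Y_{\rm cs}}B$. Then $X$ is proper over $Y_M$.

The morphism $X_V\to Y_V$ is representable. By Lemma 3.1 it has a representable compactification $P\to Y_V$, and $P_M=X_V$.

Choose a bundle and a norm cover on $X_W$ that exhibit linearity. Restrict them to $X_E=(P_E)_M$. By Lemma 4.3 they extend to a representable $M$-modification of $P_E$. Apply Proposition 3.3 to $E\to V$ and pull back these extensions. After replacing $P$ by a representable $M$-modification, the bundle and the cover thus extend to $P_E$ itself.

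Glue $X$ and $P$ along $X_V$. This gives a stack $X^+$, proper over $Y_{M\cup V}$, with
$$X^+_{\widetilde W}=X_W\cup P_E.$$
The bundles and the covers glue on this union. The resulting frame bundle and cover are representable over $Y$: above $X_W$ by their choice, and above $P_E$ because $P_E\to Y$ is representable. Hence $X^+_{\widetilde W}\to Y_{\widetilde W}$ is linear.

By Theorem 4.5 it has a linear compactification $T$, and $T_{M\cup V}=X^+_{\widetilde W}$ by $(*)$. Now $\widetilde W$ is an étale neighbourhood of $B\setminus(M\cup V)\subset\overline C$. So $X^+$ and $T$ glue to a stack $\overline X$, proper over $Y$. It satisfies $\overline X_M=X$, $\overline X_V=P$ and $\overline X_{\widetilde W}=T$. The last two identities show that $\overline X\to Y$ is elementary. ∎

An **$M$-tower** is a finite composite of elementary $M$-modifications. Towers are stable under base change by (P1).

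**Corollary 5.3 (towers extend).** *Let $M$ and $V$ be open in a space $B$, and let $Y$ be a stack over $B$. Every $M$-tower $Y'\to Y_V$ is the restriction over $V$ of an $M$-modification of $Y$.*

*Proof.* By induction on the length of the tower, we may assume that $Y'\to Y_V$ is elementary. Glue $Y'$ to $Y_M$ to obtain an $M$-modification $Y^+\to Y_{M\cup V}$.

Choose $C\subset Y'_{\rm cs}$ and $W$ as in Definition 5.1. Since $Y'\to Y_V$ is an isomorphism over $M$, we may remove from $C$ all points lying over $M$. Then $C$ is closed in $Y^+_{\rm cs}$, and $W$ is an étale neighbourhood of it there. So $Y^+\to Y$ is elementary. Apply Proposition 5.2 and $(*)$. ∎

**Proposition 5.4 (towers are cofinal).** *Let $E\to B$ be an étale morphism of spaces, $M\subset B$ an open subspace, and $Y$ a stack over $B$. For every $M$-modification $X\to Y_E$ there is an $M$-tower $Y'\to Y$ such that $Y'_E\to Y_E$ factors through $X$.*

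*Proof.* We first reduce to the case where $Y\to B$ and $X\to E$ are proper and quasi-finite.

Replace $B$ by $Y_{\rm cs}$, and replace $M$ and $E$ by their pullbacks. Then $E=(Y_E)_{\rm cs}$, and $X_{\rm cs}\to E$ is a representable $M$-modification. Proposition 3.3 gives a representable $M$-modification $B'\to B$ and an $E$-morphism $E'=E\times_BB'\to X_{\rm cs}$.

The map $Y_{B'}\to Y$ is representable, hence elementary. So it suffices to treat the $M$-modification
$$X\times_{X_{\rm cs}}E'\longrightarrow Y_{E'}$$
over $B'$. This achieves the reduction.

Now repeat the proof of Proposition 3.3, requiring of a stage that $Y'\to Y$ be an $M$-tower. We make two changes.

In Step 1, after finding $F$, let $R_0$ be the Weil restriction of $X_F\to Y_F$ along $Y_F\to Y_W$. By its local description as a fibre product, $R_0$ is proper and quasi-finite over $W$. By Lemma 2.1(b), we may refine the chart so that $R_0$ has a finite flat cover by a scheme. Then shrink as in Lemma 2.1(a), as before. The morphism $R_0\to Y$ is linear.

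In Step 3, the finite morphism $X'\to X\times_YY'$ induces a morphism
$$R\longrightarrow R_0\times_YY'.$$
Étale locally on $W$ this is a product of finite morphisms, so it is finite. By (P1), the morphism $R\to Y'$ is linear. Since $R^+_V=Y'_V$ and $R^+_W=R$, the morphism $R^+\to Y'$ is elementary. Use Proposition 5.2 to choose an elementary compactification $Y''\to Y'$. Then $Y''\to Y$ is again an $M$-tower.

Steps 2 and 4 are unchanged. ∎

## 6. Compactification over the integers

**Theorem 6.1.** *Every stack $X$ has a compactification over $\mathbb Z$.*

*Proof.* Put $M=X_{\rm cs}$. Let $M_0\subset M$ be maximal among open subspaces for which $X_{M_0}$ has a compactification, and suppose that $M_0\ne M$.

By Lemma 2.1 we may replace $M$ by an open subspace strictly containing $M_0$, and $X$ by its preimage, so that the following holds. The set $C=M\setminus M_0$ has an étale neighbourhood $W$ for which $X_W$ has a finite flat cover by a scheme. We will compactify $X$, contradicting maximality.

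By (F2) and Lemma 3.2, choose a space $B\supset M$, proper over $\mathbb Z$, and an étale neighbourhood $\widetilde W\to B$ of $\overline C$ with $\widetilde W_M=W$. Put
$$V=B\setminus\overline C,\qquad E=V\times_B\widetilde W.$$
Then $E\to\widetilde W$ is an open immersion, $E\to V$ is étale, and $X_V=X_{M_0}$.

*Step 1: two local models.* Let $K$ be a compactification of $X_V$ over $\mathbb Z$. The morphism $X_V\to K\times V$ is representable, so Lemma 3.1 compactifies it. We obtain a proper morphism $P\to V$ with $P_M=X_V$.

The morphism $X_W\to\widetilde W$ is linear. Theorem 4.5 gives a proper morphism $T\to\widetilde W$ with $T_M=X_W$.

We will modify $P$ and $T$ until they agree over $E$.

*Step 2: make $T_E$ dominate $P_E$.* The diagonal
$$X_E\longrightarrow X_E\times_EX_E=(P_E\times_ET_E)_M$$
is finite. Extend it to a finite morphism $G\to P_E\times_ET_E$. Then $G$ is an $M$-modification of both $P_E$ and $T_E$.

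Apply Proposition 5.4 to $E\to\widetilde W$ and $G\to T_E$. After replacing $T$ by an $M$-modification, we obtain an $E$-morphism
$$v:T_E\longrightarrow P_E$$
that restricts to the identity of $X_E$. It is an $M$-modification.

*Step 3: dominate in the other direction.* Apply Proposition 5.4 to $E\to V$ and $v$. We obtain an $M$-tower $P'\to P$ and a morphism $u:P'_E\to T_E$ over $P_E$. The morphism $u$ factors as
$$P'_E\longrightarrow P'_E\times_{P_E}T_E\longrightarrow T_E.$$
The first arrow is a graph, hence a finite $M$-modification. The second is a base change of the tower $P'\to P$. So $u$ is itself an $M$-tower.

*Step 4: extend and glue.* By Corollary 5.3, the morphism $u$ extends to an $M$-modification $T'\to T$. Thus $T'_E=P'_E$.

By (F6), the proper morphisms $P'\to V$ and $T'\to\widetilde W$ glue to a proper morphism $\overline X\to B$ with finite diagonal. Over $M$, the gluing datum consists of $X_V$, $X_W$ and the identity of $X_E$. Hence $\overline X_M\cong X$. Since $B$ is proper over $\mathbb Z$, this compactifies $X$. ∎

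## 7. General bases and consequences

We now drop the finiteness conventions of Section 2. We need two further results.

**(F7) Approximation** [R4, Theorems A, C, D]. Let $X$ and $S$ be quasi-compact algebraic stacks with quasi-finite and separated diagonals. Every quasi-coherent sheaf on $X$ is the filtered union of its subsheaves of finite type. Every separated morphism $X\to S$ factors as an affine morphism $X\to X_0$ followed by a finitely presented morphism $X_0\to S$ with finite diagonal.

**(F8) Local structure** [HR, Theorem 4.1, Proposition 3.3 and the proof of Lemma 3.4]. A qcqs algebraic stack $S$ with quasi-finite diagonal has a filtration $\emptyset=S_0\subset\dots\subset S_r=S$ by quasi-compact opens with the following property. Each $S_i\setminus S_{i-1}$ has an étale neighbourhood $W_i\to S_i$ that is a quasi-compact open in a stack with a finite locally free cover by an affine scheme. In particular, $W_i$ has finite diagonal.

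### Proof of Theorem A

*First suppose that $S$ has finite diagonal.* Then so does $X$. By (F7) over $\mathbb Z$, there is an affine morphism $X\to X_0$, where $X_0$ is of finite type over $\mathbb Z$ with finite diagonal.

Compactify $X_0\subset\overline X_0$ by Theorem 6.1, and blow up the boundary to make this inclusion affine. Then
$$g:X\longrightarrow Y=\overline X_0\times S$$
is affine and of finite type, and $Y\to S$ is proper with finite diagonal.

By (F7), a submodule $\mathcal F$ of finite type generates the algebra $g_*\mathcal O_X$. This gives a quasi-compact immersion $X\to\mathbb P_Y(\mathcal F\oplus\mathcal O_Y)$. Its schematic closure is the required compactification.

*In general*, take $S_i$ and $W_i$ as in (F8). We construct open immersions $X=X^{(0)}\subset\dots\subset X^{(r)}$ over $S$, such that each $X^{(i)}\to S$ is of finite type, has finite diagonal, and is proper over $S_i$.

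Given $X'=X^{(i-1)}$, compactify $X'_{W_i}\to W_i$ by the first case. By $(*)$, this changes nothing over $S_{i-1}$. Glue the result to $X'_{S_{i-1}}$ by (F6). We obtain a proper morphism $P\to S_i$ with finite diagonal, containing $X'_{S_i}$ as an open substack.

Let $X^{(i)}$ be the union of $X'$ and $P$ along $X'_{S_i}$. Its restriction over $S_i$ is $P$. Its diagonal over $S$ is finite, because $X^{(i)}\times_SX^{(i)}$ is covered by the opens $X'\times_SX'$ and $P\times_SP$. Finally, take $\overline X=X^{(r)}$. ∎

### Proof of Corollary B

Affine and proper morphisms are separated, which gives one implication. For the other, factor $X\to X_0\to S$ by (F7), and compactify $X_0\subset\overline X_0$ by Theorem A.

By (F7) and the quasi-compactness of $X_0$, its complement is defined by an ideal of finite type. After blowing up this ideal, $X_0\to\overline X_0$ is affine. Then $X\to\overline X_0\to S$ is the required factorization. ∎

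### Proof of Corollary C

Take a compactification $X\subset X'$ from Theorem A. As in Lemma 4.3, we may assume that the rank $n$ bundle associated with $P$ extends to $X'$. Let $P'$ be the frame bundle of the extension.

The stack $P'$ has finite diagonal. By the Keel–Mori theorem it has a coarse space $\overline P$, separated and of finite type over the field. Since coarse spaces commute with flat base change, $\mathrm{GL}_n$ acts on $\overline P$, and $P$ is an invariant open subspace.

The quotient $[\overline P/\mathrm{GL}_n]$ has affine diagonal and receives a proper surjection from the proper stack $X'$. The argument of Step 3 of Theorem 4.5 shows that it is proper with finite diagonal. ∎

**Example 7.1.** Finiteness of the diagonal in Theorem A cannot be weakened to separatedness. Let $R$ be a discrete valuation ring with fraction field $K$, and let $A/K$ be an elliptic curve with $j(A)\notin R$. Then $BA\to\operatorname{Spec}R$ is separated and of finite type.

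Suppose that $BA$ is open in a proper $R$-stack $\overline X$. Its closure meets the special fibre. Using a smooth atlas, we find a discrete valuation ring $R'$ dominating $R$, with fraction field $K'$, and an $R'$-point of $\overline X$ whose generic point lies in $BA$.

The automorphism group of this point is proper over $R'$ and has generic fibre $A_{K'}$. The schematic closure $G$ of that fibre is a proper commutative group space. For a prime $\ell$ invertible in $R'$, each $G[\ell^m]$ is proper and unramified, hence finite and unramified. So the Tate module of $A_{K'}$ is unramified. By the Néron–Ogg–Shafarevich criterion, $A_{K'}$ has good reduction. This contradicts $j(A)\notin R'$.

## References

* [BS] M. Bhargava, M. Satriano, *On a notion of "Galois closure" for extensions of rings*, J. Eur. Math. Soc. 16 (2014).
* [C] B. Conrad, *Deligne's notes on Nagata compactifications*, J. Ramanujan Math. Soc. 22 (2007).
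* [CLO] B. Conrad, M. Lieblich, M. Olsson, *Nagata compactification for algebraic spaces*, J. Inst. Math. Jussieu 11 (2012).
* [EHKV] D. Edidin, B. Hassett, A. Kresch, A. Vistoli, *Brauer groups and quotient stacks*, Amer. J. Math. 123 (2001).
* [HR] J. Hall, D. Rydh, *Addendum: Étale dévissage, descent and pushouts of stacks*, J. Algebra 498 (2018); arXiv:1712.07976.
* [KM] S. Keel, S. Mori, *Quotients by groupoids*, Ann. of Math. 145 (1997).
* [Kn] D. Knutson, *Algebraic Spaces*, Lecture Notes in Math. 203, Springer, 1971.
* [Kr] A. Kresch, *On the geometry of Deligne–Mumford stacks*, Proc. Sympos. Pure Math. 80, Part 1 (2009).
* [LMB] G. Laumon, L. Moret-Bailly, *Champs algébriques*, Springer, 2000.
* [N] M. Nagata, *A generalization of the imbedding problem of an abstract variety in a complete variety*, J. Math. Kyoto Univ. 3 (1963).
* [RG] M. Raynaud, L. Gruson, *Critères de platitude et de projectivité*, Invent. Math. 13 (1971).
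* [R1] D. Rydh, *Compactification of tame Deligne–Mumford stacks*, preliminary draft, 2011.
* [R2] D. Rydh, *Étale dévissage, descent and pushouts of stacks*, J. Algebra 331 (2011).
* [R3] D. Rydh, *Existence and properties of geometric quotients*, J. Algebraic Geom. 22 (2013).
* [R4] D. Rydh, *Noetherian approximation of algebraic spaces and stacks*, J. Algebra 422 (2015).
* [T] M. Temkin, *Relative Riemann–Zariski spaces*, Israel J. Math. 185 (2011).
* [TT] M. Temkin, I. Tyomkin, *On relative birational geometry and Nagata's compactification*, Int. Math. Res. Not. (2018).
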